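# Effective slip condition for the sedimentation of a non-dilute random suspension using homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dilute calculations predict that a statistically homogeneous suspension settling in a vessel develops a mean circulation, called intrinsic convection. At a fixed volume fraction its description has remained open. We consider three-dimensional random suspensions of separated rigid spheres, generated by a finite-range rule, with no smallness assumption on the volume fraction. We prove that in every smooth container the ensemble-averaged velocity converges in $L^2$. The limit satisfies (i) the unforced Stokes system with the effective viscosity, (ii) impermeability of the wall and (iii) a prescribed tangential slip. The slip comes from a boundary layer and depends on the container only through the local normal. For thick depletion layers we compute its leading term, which shows that the convection does not vanish.

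**Keywords.** Sedimentation, intrinsic convection, slip velocity, boundary layers, very weak solutions, stochastic homogenization

## 1 Introduction

The aim of this paper is to find the mean flow of a concentrated suspension which settles under gravity in a large container.

We start from the steady Stokes system around rigid spheres whose radius is $\varepsilon$ times the size of the container. In the bulk, their weight is balanced by a pressure gradient. Near the wall there is a layer of width $O(\varepsilon)$ which the centres cannot enter, and there the balance fails. The question is what this thin layer does to the flow as $\varepsilon\to0$.

Batchelor [4] computed the settling speed of an unbounded dilute suspension. Beenakker and Mazur [5] found that the speed in a vessel depends on its shape, however distant the walls are, while the speed relative to the local mean flow does not. The mean flow was then described by Nozières [23], by Geigenmüller and Mazur [14], and by Bruneau, Feuillebois, Anthore and Hinch [7], who reduced it to a Stokes flow driven by a wall slip. These arguments are phenomenological, or formal and of first order in the volume fraction.

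On the rigorous side, Hillairet and Höfer [18] identified a related flow for well-separated particles, caused by inhomogeneities in the bulk. Gérard-Varet and Mecherbet [16] derived a Navier-type wall law near a vertical wall, in a different regime with a macroscopic depleted layer. At a fixed volume fraction, Duerinckx and Gloria developed a large-scale regularity theory [10] and constructed the bulk settling flow [11]. The work closest to ours is their recent article [12]. It obtains the intrinsic *relative* settling speed as a limit over finite containers, and it explicitly leaves non-dilute intrinsic convection for future work. We solve this problem for the ensembles described in Section 2.1.

Our starting point is the analysis of forced infiltration into a porous medium by Carraro, Goll, Marciniak-Czochra and Mikelić [9], which builds on [19]. There, a large pressure gradient drives an oscillating velocity of order one. A boundary layer repairs its trace and leaves behind a tangential slip of order one. The effect on the free fluid is then measured by transposition, that is, through very weak solutions. In sedimentation, the hydrostatic pressure of the particles plays the role of the Darcy pressure.

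There is an additional obstacle here. Velocity fluctuations are expected to be of size $\varepsilon^{-1/2}$ [8, 11], so the trace to be repaired is much larger than the effect we look for. We split it into short and long waves. The short waves have a stationary vector potential and are treated by a boundary layer. The long waves have zero mean, so they enter the transposed equation only through their covariance with the adjoint wall stress. We show that this covariance is small, using interior regularity alone.

Several tools are borrowed. Local rigidification and sensitivity estimates are used in the spirit of [10, 11]. Normal-dependent effective boundary data, and their study by duality, appear in periodic homogenization in [15, 2]. Stationary half-space layers were used in [3]. Our passage to the limit combines ideas from boundary layer two-scale convergence [1] and stochastic unfolding [6, 22].

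Section 2 contains the models and the two theorems. Section 3 compares them with the classical predictions. The proofs are in Sections 4 and 5.

## 2 Problem setting and main results

### 2.1 The geometry

Let $\eta$ be a homogeneous Poisson process on $\mathbb R^3\times[0,1]$ with intensity measure $\mu$. The last coordinate is a mark. The set $P\subset\mathbb R^3$ of particle centres satisfies the following, for some $\rho>0$ and $0<\delta\le1$.

* **(H1)** $P=\Phi(\eta)$, where $\Phi$ is measurable and commutes with translations. For every Borel set $A$, the set $P\cap A$ is determined by the points of $\eta$ located within distance $\rho$ of $A$.
* **(H2)** Distinct centres are at least $2+2\delta$ apart.

The Matérn hard-core processes of types I and II are examples. We put $I=\bigcup_{c\in P}B(c,1)$ and $\chi=1_I$. The volume fraction $\lambda=\mathbb E\chi>0$ is fixed.

Let $T_a\eta$ be the translate of $\eta$ by $-a$. A random field is *stationary* if $F(y+a;\eta)=F(y;T_a\eta)$ for all $a$. It is *$\nu$-stationary* if this holds for all $a\perp\nu$.

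The container $\Omega\subset\mathbb R^3$ is a bounded smooth domain with **inward** unit normal $\nu$. We set $G=\Omega/\varepsilon$ and let $t(y)$ be the signed distance to $\partial G$, positive inside. Given an exclusion distance $\kappa\ge1+\delta$, we retain the centres
$$P_\varepsilon=\{c\in P:\ t(c)>\kappa\}.$$
The union of the corresponding balls is $I_\varepsilon$, and its indicator function is $\chi_\varepsilon$.

### 2.2 The microscopic model

Let the unit vector $e$ be the direction of gravity, and let $D$ be the symmetric gradient. The non-dimensional velocity, extended inside the particles, solves
$$
\begin{gathered}
-\varepsilon^2\Delta u^\varepsilon+\nabla p^\varepsilon=0\ \text{ in }\Omega\setminus\varepsilon\overline{I_\varepsilon},\qquad \operatorname{div}u^\varepsilon=0\ \text{ in }\Omega,\\
Du^\varepsilon=0\ \text{ in }\varepsilon I_\varepsilon,\qquad u^\varepsilon=0\ \text{ on }\partial\Omega .
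\end{gathered}\tag{2.1}
$$
On each particle $B$, the stress $2\varepsilon^2Du^\varepsilon-p^\varepsilon\mathrm{Id}$ exerts the force $-|B|e$ and no torque. In these units an isolated sphere falls with velocity $V^{St}=\frac29e$.

Let $I'$ be a union of particles. We call an $H^1_{loc}$ field *$I'$-admissible* if it is divergence free and its symmetric gradient vanishes in $I'$. An *$I'$-test field* is an admissible field on $\mathbb R^3$ with bounded support. Let $H_\varepsilon$ be the space of $I_\varepsilon$-admissible fields in $H^1_0(G)$, extended by zero, and put $a(\varphi,\varphi')=2\int D\varphi:D\varphi'$. Then $u(y)=u^\varepsilon(\varepsilon y)$ is the unique solution of
$$u\in H_\varepsilon,\qquad a(u,\varphi)=\int\chi_\varepsilon\,e\cdot\varphi\qquad\forall\varphi\in H_\varepsilon. \tag{2.2}$$

### 2.3 The boundary layers and the effective coefficients

We write $B_L=B(0,L)$, $[F](y)=\|F\|_{L^2(B(y,1))}$ and $(\nabla\varphi)_{ij}=\partial_j\varphi_i$.

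By (H1), the set $I$ is stationary and ergodic. The Poincaré inequality for $\eta$ [21] gives the variance inequality (Mix$^+$) of [10], with a compactly supported weight. We may therefore use the following results of [10, Lemma 1, Theorems 2, 3, 5 and Section 4].

**(F1) Correctors.** For trace-free matrices $E$ there are random fields $\psi_E,J_E,\zeta_E$, linear in $E^{sym}$, with these properties.

* The field $\psi_E$ is stationary, and $[\psi_E]$, $[\nabla\psi_E]$ have all moments. The field $Ey+\psi_E$ is $I$-admissible and $a$-orthogonal to all $I$-test fields.
* The extended stress $J_E$ is stationary, symmetric, square integrable and divergence free. Outside $I$ it equals $2D(Ey+\psi_E)$ up to a multiple of $\mathrm{Id}$.
* Up to a multiple of $\mathrm{Id}$, we have $\mathbb EJ_E=2\mathbb BE^{sym}$. The effective viscosity $\mathbb B$ is symmetric and positive definite on trace-free symmetric matrices.
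* We have $(J_E-\mathbb EJ_E)_{ij}=\partial_k\zeta_{E,ijk}$, where $\zeta_{E,ijk}=-\zeta_{E,ikj}$ and $\sup_y\mathbb E|\zeta_E(y)|^2<\infty$.

**(F2) Interior Lipschitz estimate.** There is a stationary field $r_*\ge1$ with all moments such that the following holds almost surely. If $h$ is $I$-admissible in $B(z,\ell)$ and $a$-orthogonal to the $I$-test fields supported there, then
$$\|\nabla h\|_{L^2(B(z,r))}\le C(r/\ell)^{3/2}\|\nabla h\|_{L^2(B(z,\ell))},\qquad r_*(z)\le r\le \ell.$$

**(F3) Meyers estimate.** There is $p>2$ with the following property. Let $S$ be a compactly supported random symmetric matrix field. Let $w\in\dot H^1(\mathbb R^3)$ be the $I$-admissible solution of $a(w,\varphi)=-\int S:D\varphi$ for admissible $\varphi\in\dot H^1(\mathbb R^3)$. Then $\mathbb E\int[\nabla w]^p\le C\,\mathbb E\int[S]^p$.

The first auxiliary problem is the bulk settling problem of [11]. Find an $I$-admissible field $W$, with stationary square integrable gradient, such that
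$$a(W,\varphi)=\int\chi\,e\cdot\varphi\ \text{ for all $I$-test fields},\qquad \mathbb E\nabla W=0,\qquad\int_{B_1}W=0. \tag{2.3}$$
It has a unique solution, and $\mathbb EW=0$. The particles carry an internal stress $\tau$, which is stationary, square integrable and zero outside $I$. It satisfies
$$a(W,\varphi)+\int\tau:D\varphi=\int\chi\,e\cdot\varphi \tag{2.4}$$
for every divergence-free $\varphi\in H^1(\mathbb R^3)$ of bounded support. Both fields are constructed in Proposition 7.

Fix a smooth radial probability density $j$ supported in $B_1$. For $R\ge1$ put $j_R=R^{-3}j(\cdot/R)$ and $W_R=j_R*W$. Let $n(y)=1/(4\pi|y|)$. By Newton's theorem, $n-n*j_R$ is supported in $\overline{B_R}$. Hence
$$A_R=(n-n*j_R)*\operatorname{curl}W\qquad\text{satisfies}\qquad \operatorname{curl}A_R=W-W_R. \tag{2.5}$$
The field $A_R$ is stationary. By the Calderón–Zygmund inequality, it and its first two derivatives have finite second moments.

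We now define the boundary layer. For a unit vector $\nu$, let $\mathbb H_\nu=\{y\cdot\nu>0\}$. Let $I_\nu$ be the union of the particles with $c\cdot\nu>\kappa$, and $\chi_\nu$ its indicator function. For a $\nu$-stationary field $F$, set
$$\langle F\rangle_\nu=\int_0^\infty\mathbb E\,F(t\nu)\,dt .$$
Given $s\perp\nu$, we seek a $\nu$-stationary, $I_\nu$-admissible field $\beta=\beta^{\nu,s}$, vanishing outside $\mathbb H_\nu$, such that
$$
\begin{gathered}
a(\beta,\varphi)=0\quad\text{for all $I_\nu$-test fields vanishing outside }\mathbb H_\nu,\\
\big\langle|\nabla\beta-s\otimes\nu-\nabla\psi_{s\otimes\nu}|^2\big\rangle_\nu<\infty .
\end{gathered}\tag{2.6}
$$
By Proposition 11 there is exactly one solution, so it is linear in $s$.

Fix a smooth function $\theta$ with $\theta(t)=1$ for $t\le\delta/2$ and $\theta(t)=0$ for $t\ge\delta$. Define $m_R(\nu)\in\nu^\perp$ by
$$m_R(\nu)\cdot s=\Big\langle(\chi-\chi_\nu)(\tau:D\beta-e\cdot\beta)+2D\beta:D\operatorname{curl}\big(\theta(y\cdot\nu)A_R\big)\Big\rangle_\nu . \tag{2.7}$$
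The integrand vanishes for $y\cdot\nu>\kappa+1$. Let $M(\nu)$ be the symmetric positive definite operator on $\nu^\perp$ given by
$$s'\cdot M(\nu)s=2(s'\otimes\nu)^{sym}:\mathbb B(s\otimes\nu)^{sym}.$$
The slip velocity is
$$U^{sl}(\nu)=M(\nu)^{-1}m(\nu),\qquad m(\nu)=\lim_{R\to\infty}m_R(\nu). \tag{2.8}$$

### 2.4 The macroscopic model

The effective problem is
$$-\operatorname{div}(2\mathbb BDU)+\nabla\Pi=0,\quad\operatorname{div}U=0\ \text{ in }\Omega,\qquad U=U^{sl}(\nu)\ \text{ on }\partial\Omega . \tag{2.9}$$
We shall only know that the boundary datum is bounded and measurable, so we define solutions by transposition. Let $L^2_\sigma(\Omega)$ be the $L^2$-closure of the divergence-free fields in $C_c^\infty(\Omega)$, and let
$$\mathcal V=\{\bar v\in H^2(\Omega)\cap H^1_0(\Omega):\operatorname{div}\bar v=0\},\qquad \mathcal L\bar v=-\operatorname{div}(2\mathbb BD\bar v).$$
For $\bar v\in\mathcal V$, the vector $\partial_\nu\bar v$ is tangential and $\nabla\bar v=\partial_\nu\bar v\otimes\nu$ on $\partial\Omega$. A very weak solution of (2.9) is a field $U\in L^2_\sigma(\Omega)$ with
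$$\int_\Omega U\cdot\mathcal L\bar v=\int_{\partial\Omega}U^{sl}(\nu)\cdot(2\mathbb BD\bar v)\nu\,dS=\int_{\partial\Omega}m(\nu)\cdot\partial_\nu\bar v\,dS\qquad\forall\bar v\in\mathcal V. \tag{2.10}$$
By $H^2$-regularity for constant coefficient Stokes systems [17], the Leray projection of $\mathcal L$ is an isomorphism from $\mathcal V$ onto $L^2_\sigma(\Omega)$. Thus $U$ exists and is unique.

### 2.5 The main results

**Theorem 1.** *Assume (H1)–(H2) and let $\kappa\ge1+\delta$. The limit (2.8) exists uniformly in $\nu$ and does not depend on $j$ or $\theta$. For every bounded smooth container, $U^{sl}(\nu(\cdot))\in L^\infty(\partial\Omega)$ and*
$$\mathbb E\,u^\varepsilon\to U\quad\text{strongly in }L^2(\Omega), \tag{2.11}$$
*where $U$ is the very weak solution of (2.9). The mean particle flux satisfies*
$$\mathbb E\big[\chi_\varepsilon(\cdot/\varepsilon)\,u^\varepsilon\big]\to\lambda\,(V^{rel}+U)\quad\text{in }\mathcal D'(\Omega), \tag{2.12}$$
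*where the constant vector $V^{rel}=\lambda^{-1}\lim_{R\to\infty}\mathbb E[\chi(W-W_R)]$ is independent of $\Omega$ and $\kappa$.*

By following the dependence on $\kappa$ in the proof, we also obtain the leading term of the slip. Write $e_{\tan}=e-(e\cdot\nu)\nu$.

**Theorem 2.** *Assume (H1)–(H2). There is a constant $C$, depending only on the random suspension, such that for all $\nu$ and all $\kappa\ge1+\delta$,*
$$\Big|U^{sl}(\nu)+\frac{\lambda\kappa^2}{2}\,e_{\tan}\Big|\le C\kappa . \tag{2.13}$$
*Consequently there is $\kappa_0$ such that $U\not\equiv0$ in every container whenever $\kappa\ge\kappa_0$.*

**Remark 3.** The new statements are (2.11), with the law (2.8)–(2.9), and (2.13). Shape independence of the relative velocity was predicted in [5] and proved in [12]. We include a short argument in our setting, so that (2.12) gives the settling velocity in the frame of the container.

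**Remark 4.** The results concern the instantaneous velocity for a prescribed ensemble, obtained by deleting the particles near the wall. We prove no convergence rate, and we do not determine the sign of the slip for $\kappa$ close to $1$. In view of [8], the expectation in (2.11) is not expected to be removable.

## 3 Comparison of the effective slip condition with the classical predictions

Suppose that $\Phi$ also commutes with orthogonal maps, as it does for the Matérn processes. Then $\mathbb B$ is a scalar $\bar\mu$. The map $e\mapsto U^{sl}(\nu)$ is linear and takes values in $\nu^\perp$. By uniqueness of the auxiliary fields, it is equivariant under the simultaneous action of $O(3)$ on $e$ and $\nu$. Therefore
$$U^{sl}(\nu)=-c_*\,e_{\tan}$$
for a single constant $c_*$. This is the form of the slip found in the dilute theories [14, 7], and it remains exact at finite concentration.

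Theorem 2 gives
$$c_*=\tfrac94\lambda\kappa^2|V^{St}|+O(\kappa).$$
The leading term does not involve $\bar\mu$. Setting $\kappa=1$ in it formally gives the point-force value $\frac94\lambda|V^{St}|$ of [7].

In the unit ball the solution of (2.9) is explicit:
$$U(x)=c_*\big((1-2|x|^2)e+(e\cdot x)x\big),\qquad \Pi=-10\,c_*\bar\mu\,e\cdot x .$$
For $c_*>0$ the suspension rises along the wall and descends in the middle. The limiting particle velocity at the centre is $V^{rel}+c_*e$.

## 4 Proof of Theorem 1 via transposition and incremental correction

Constants $C$ do not depend on $\varepsilon,R,\nu,\kappa$ unless indicated by a subscript. The parameter $\varepsilon$ is small in terms of $\kappa$ and $\Omega$. Unlabelled norms are $L^2$ norms.

### 4.1 Auxiliary estimates and the bulk flow

We use Bogovskii's right inverse of the divergence and Korn's inequalities [13]. The bound for the gradient of Bogovskii's operator is invariant under dilations. For divergence-free $\varphi$ in $H^1_0$ or in $\dot H^1(\mathbb R^3)$, we have $a(\varphi,\varphi)=\|\nabla\varphi\|^2$.

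Let $\varphi$ be divergence free in $B(c,1)$. Subtract its $L^2$-projection on rigid motions, and extend the result to a divergence-free field $K_c\varphi\in H^1_0(B(c,1+\delta))$. This is possible because the flux through the sphere is zero. We use one fixed linear extension, translated to $c$. Then $K_c\varphi$ depends only on $D\varphi|_{B(c,1)}$, and
$$DK_c\varphi=D\varphi\ \text{ in }B(c,1),\qquad\|K_c\varphi\|_{H^1}\le C\|D\varphi\|_{L^2(B(c,1))}. \tag{4.1}$$
The supports are disjoint by (H2). Hence, for divergence-free $\varphi$, the field $\mathcal R\varphi=\varphi-\sum_{c\in P}K_c\varphi$ is $I$-admissible and
$$\|\nabla(\mathcal R\varphi-\varphi)\|\le C\|D\varphi\|_{L^2(I)}. \tag{4.2}$$
We define $\mathcal R_\varepsilon$ and $\mathcal R_\nu$ in the same way for $I_\varepsilon$ and $I_\nu$. Since $\kappa\ge1+\delta$, they do not change the trace on the wall.

**Lemma 5.** *Let $w\in H_\varepsilon$ and $V\in H^1_0(G)$ satisfy $|a(w-V,\varphi)|\le\Theta\|\nabla\varphi\|$ for all $\varphi\in H_\varepsilon$. Then*
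$$\|\nabla(w-V)\|\le C\big(\Theta+\|\operatorname{div}V\|+\|DV\|_{L^2(I_\varepsilon)}\big).$$

*Proof.* Remove the divergence of $V$ by Bogovskii's operator and apply $\mathcal R_\varepsilon$. This gives $\tilde V\in H_\varepsilon$, with $\|\nabla(V-\tilde V)\|$ bounded by the last two terms. Now test with $\varphi=w-\tilde V$. ∎

A field $h$ whose gradient is stationary, square integrable and of mean zero satisfies almost surely
$$\|\nabla h\|_{L^2(B_L)}=O(L^{3/2}),\qquad\|h\|_{L^2(B_L)}=o(L^{5/2}). \tag{4.3}$$
If $\int_{B_1}h=0$, this also holds in mean square. These are standard consequences of the ergodic theorem [20].

**Lemma 6.** *(i) Almost surely, every $I$-admissible field $h$ which satisfies (4.3) and is $a$-orthogonal to all $I$-test fields is constant. (ii) Problem (2.6) has at most one solution.*

*Proof.* In case (ii), let $h$ be the difference of two solutions. For $L\ge4$ take a cut-off $\xi$ between $B_L$ and $B_{2L}$. Remove the divergence $\nabla\xi\cdot h$ of $\xi h$ in $B_{2L}$, respectively in $B_{2L}\cap\mathbb H_\nu$. Then apply $\mathcal R$, respectively $\mathcal R_\nu$. Since $Dh=0$ in the particles, we obtain a test field $\varphi$ supported in $B_{3L}$ with $\|D\varphi-\xi Dh\|\le CL^{-1}\|h\|_{L^2(B_{2L})}$. Therefore
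$$\|Dh\|^2_{L^2(B_L)}\le CL^{-1}\|Dh\|_{L^2(B_{3L})}\|h\|_{L^2(B_{2L})}. \tag{4.4}$$

In case (i) the right side is $o(L^3)$. Korn's inequality and (4.3) give $\|\nabla h\|_{L^2(B_L)}=o(L^{3/2})$. Then (F2) gives $\nabla h=0$.

In case (ii), take expectations in (4.4) and divide by $L^2$. With $t=y\cdot\nu$,
$$\langle1_{t<L/2}|Dh|^2\rangle_\nu\le C\langle|\nabla h|^2\rangle_\nu^{1/2}\,\langle1_{t<2L}L^{-2}|h|^2\rangle_\nu^{1/2}.$$
Hardy's inequality gives $\langle t^{-2}|h|^2\rangle_\nu<\infty$, so the last factor tends to zero by dominated convergence. Thus $h$ is a rigid motion which vanishes on a half-space, and $h=0$. ∎

For $(z,\vartheta)\in\mathbb R^3\times[0,1]$, a superscript $+$ denotes evaluation at $\eta+\delta_{(z,\vartheta)}$. By the Mecke formula [21], an almost sure property of $\eta$ holds for this configuration $\mathbb P\otimes\mu$-almost everywhere. The sets $P$ and $P^+$ differ by a bounded number of centres, all within distance $\rho$ of $z$. We put $O_z=B(z,\rho+2)$.

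**Proposition 7.** *Problem (2.3) has a unique solution, and $\mathbb E[\nabla W]^p<\infty$. There is a field $\tau$ as in (2.4). Moreover,*
$$\|\nabla(W^+-W)\|_{L^2(\mathbb R^3)}\le C\big(1+\|\nabla W\|_{L^2(O_z)}\big). \tag{4.5}$$
*The quantity*
$$\omega(R)=\int_0^1\Big(\mathbb E\|\nabla(W_R^+-W_R)\|^p_{L^2(\mathbb R^3)}\Big)^{1/p}d\vartheta \tag{4.6}$$
*is independent of $z$, is bounded, and tends to zero as $R\to\infty$.*

*Proof.* Existence in $L^2$ goes back to [11]. We give a construction which yields the higher moment. Define
$$b(y)=\lim_{L\to\infty}\int_{B_L}\frac{y'}{4\pi|y'|^3}\,(\chi(y-y')-\lambda)\,dy' .$$
By (H1), the integral splits into a fixed number of sums of independent, bounded, centred variables. The kernel is square integrable at infinity. By Hoeffding's inequality the limit therefore exists in every $L^q(\mathbb P)$, $q<\infty$. The field $b$ is stationary, $\operatorname{curl}b=0$ and $\operatorname{div}b=\chi-\lambda$. Consequently
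$$S=b\otimes e+e\otimes b-(b\cdot e)\mathrm{Id}\qquad\text{satisfies}\qquad\operatorname{div}S=(\chi-\lambda)e.$$
Test fields have zero integral, so $-\int S:D\varphi=\int\chi e\cdot\varphi$ for each of them.

Let $Q_L$ be the centred cube of side $L$. Let $w^{L,a}$ be the solution in (F3) with source $S1_{Q_L+a}$, and put $W^L=L^{-3}\int_{Q_L}w^{L,a}\,da$. We have
$$\nabla w^{L,a}(y;\eta)=\nabla w^{L,0}(y-a;T_a\eta).$$
Jensen's inequality and (F3) give $\mathbb E[\nabla W^L](y)^p\le C$ for all $y$. The source for $W^L$ is $S$ times a deterministic function which tends to $1$ locally uniformly.

For fixed $y_0$, the difference $\nabla W^L(\cdot+y_0;\eta)-\nabla W^L(\cdot;T_{y_0}\eta)$ is $L^{-3}$ times an integral over $Q_L\triangle(Q_L-y_0)$. Since $\mathbb E\|\nabla w^{L,0}\|^2\le CL^3$, its mean square on any unit ball is at most $C|y_0|/L$. A weak limit of $\nabla W^L$ is therefore the stationary gradient of an admissible solution. If its mean is $E$, we subtract $Ey+\psi_E$. This gives $W$. Uniqueness follows from Lemma 6(i).

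On each particle $B=B(c,1)$, the space $\{D\varphi:\varphi\in H^1(B),\ \operatorname{div}\varphi=0\}$ is closed in $L^2(B)$. Let $\tau|_B$ be its unique element such that
$$\int_B\tau:D\varphi=\int\chi e\cdot K_c\varphi-a(W,K_c\varphi).$$
By (2.3), this does not depend on the extension used in $K_c$. By (4.1), $\|\tau\|_{L^2(B)}\le C(1+\|\nabla W\|_{L^2(B(c,2))})$. Testing (2.3) with $\mathcal R\varphi$ gives (2.4).

To prove (4.5), put $w_0=-\sum_{c\in P^+\setminus P}K_cW$. Then $W+w_0$ is $I^+$-admissible. By the Lax–Milgram lemma and Sobolev's inequality, there is an $I^+$-admissible $w_1\in\dot H^1(\mathbb R^3)$ such that
$$a(w_0+w_1,\varphi)=\int(\chi^+-\chi)e\cdot\varphi+\sum_{c\in P\setminus P^+}\int_{B(c,1)}\tau:D\varphi$$
for all $I^+$-admissible $\varphi\in\dot H^1(\mathbb R^3)$. The norm $\|\nabla(w_0+w_1)\|$ is bounded by the right side of (4.5). By (2.4), $W+w_0+w_1$ solves the same equation as $W^+$. Lemma 6(i), applied to the modified configuration, shows that their difference is constant. This proves (4.5).

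Finally, for every $F\in L^2(\mathbb R^3)$ we have $\|j_R*F\|\le\|F\|$ and $\|j_R*F\|\to0$. Stationarity and dominated convergence give the claims about $\omega$. ∎

### 4.2 Incremental correction, the 1st part: the adjoint flow

Fix $\bar v\in\mathcal V$ and put
$$f_\varepsilon(y)=\varepsilon(\mathcal L\bar v)(\varepsilon y),\qquad E(y)=(D\bar v)(\varepsilon y),\qquad N_\varepsilon(\bar v)^2=\|\bar v\|_{H^1}\|\bar v\|_{H^2}+\varepsilon\|\bar v\|^2_{H^2}.$$
The adjoint flow is the solution of
$$v\in H_\varepsilon,\qquad a(v,\varphi)=\int_Gf_\varepsilon\cdot\varphi\qquad\forall\varphi\in H_\varepsilon. \tag{4.7}$$
Let $E_\alpha(y)$ be the coordinates of $E(y)$ in a basis of trace-free symmetric matrices. Let $\psi_\alpha,J_\alpha,\zeta_\alpha$ be the fields of (F1) for this basis. Repeated indices are summed.

**Proposition 8.** *The error $Z=\nabla v-(\nabla\bar v)(\varepsilon\cdot)-E_\alpha\nabla\psi_\alpha$ satisfies*
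$$\varepsilon^2\,\mathbb E\|Z\|^2_{L^2(G)}\le C\kappa N_\varepsilon(\bar v)^2. \tag{4.8}$$

This is a variant of [10, Theorem 6], with the dependence on $\bar v$ and $\kappa$ that we need.

*Proof.* Let $V=\varepsilon^{-1}\bar v(\varepsilon\cdot)+(1-\theta(t))E_\alpha\psi_\alpha\in H^1_0(G)$. Then
$$\nabla V=(\nabla\bar v)(\varepsilon\cdot)+E_\alpha\nabla\psi_\alpha+Y,\qquad|Y|\le C1_{t<\delta}|E|(|\psi|+|\nabla\psi|)+C|\nabla E||\psi|.$$
In particular $\operatorname{div}V=\operatorname{tr}Y$, and $DV=Y^{sym}$ in $I_\varepsilon$. For $\varphi\in H_\varepsilon$, (F1) gives
$$
\begin{aligned}
2\int(E+E_\alpha D\psi_\alpha):D\varphi&=\int(1-\chi)E_\alpha J_\alpha:D\varphi\\
&=\int f_\varepsilon\cdot\varphi-\int\zeta_{\alpha,ijk}\,\partial_kE_\alpha\,\partial_j\varphi_i-\int(\chi-\chi_\varepsilon)E_\alpha J_\alpha:D\varphi .
\end{aligned}
$$
Here we used $\chi_\varepsilon D\varphi=0$ and the skew symmetry of $\zeta$. The function $\chi-\chi_\varepsilon$ vanishes for $t>\kappa+1$. Since $E$ is deterministic, Lemma 5 and the moment bounds in (F1) yield
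$$\mathbb E\|Z\|^2\le C\int_{0<t<\kappa+1}|E|^2+C\int_G|\nabla E|^2 .$$
On every surface parallel and close to $\partial\Omega$, the trace inequality bounds the integral of $|\nabla\bar v|^2$ by $C\|\bar v\|_{H^1}\|\bar v\|_{H^2}$. Rescaling gives (4.8). ∎

With Poincaré's inequality along the normals, it follows that for fixed $\ell$ and small $\varepsilon$,
$$\varepsilon^2\,\mathbb E\int_{0<t<\ell}\big(|v|^2+|\nabla v|^2\big)\le C_{\ell,\kappa}N_\varepsilon(\bar v)^2. \tag{4.9}$$

### 4.3 Incremental correction, the 2nd part: reduction to the wall

On the Hilbert space $\mathcal X=\{g\in H^1(G):\operatorname{div}g=0\}$ define the adjoint wall stress
$$\Lambda(g)=a(v,\mathcal R_\varepsilon g)-\int_Gf_\varepsilon\cdot\mathcal R_\varepsilon g .$$
By (4.7), it depends only on the trace of $g$ on $\partial G$. Put $\Gamma_\varepsilon=\operatorname{curl}(\theta(t)A_R)$.

**Proposition 9.** *For every $R\ge1$,*
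$$\int_\Omega\mathbb Eu^\varepsilon\cdot\mathcal L\bar v=X_{\varepsilon,R}+\varepsilon^2\,\mathbb E\Lambda(W_R), \tag{4.10}$$
*where*
$$X_{\varepsilon,R}=\varepsilon^2\,\mathbb E\int_G\Big\{(\chi-\chi_\varepsilon)(\tau:Dv-e\cdot v)+2Dv:D\Gamma_\varepsilon\Big\}.$$
*Moreover, $|X_{\varepsilon,R}|\le C_{R,\kappa}N_\varepsilon(\bar v)$.*

*Proof.* Subtracting (2.4) from (2.2) gives
$$a(u-W,\varphi)=\int(\chi-\chi_\varepsilon)(\tau:D\varphi-e\cdot\varphi)\qquad\forall\varphi\in H_\varepsilon. \tag{4.11}$$
Since $\mathcal R_\varepsilon W=W$, we also have
$$\int_G f_\varepsilon\cdot(u-W)=a(u-W,v)+\Lambda(W).$$
The field $\Gamma_\varepsilon$ is divergence free and vanishes in $I_\varepsilon$. By (2.5) it has the same trace as $W-W_R$. Hence
$$\Lambda(W)=\Lambda(W_R)+a(v,\Gamma_\varepsilon)-\int_G f_\varepsilon\cdot\Gamma_\varepsilon .$$
Take expectations and use $\mathbb EW=\mathbb E\Gamma_\varepsilon=0$. Since $\int_\Omega u^\varepsilon\cdot\mathcal L\bar v=\varepsilon^2\int_Gf_\varepsilon\cdot u$, we obtain (4.10).

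The integrand of $X_{\varepsilon,R}$ is supported in $\{0\le t\le\kappa+1\}$, which has volume at most $C\kappa\varepsilon^{-2}$. The bound follows from (4.9) and the Cauchy–Schwarz inequality. ∎

### 4.4 Incremental correction, the 3rd part: the long waves

We have no bound on $W_R$ in $G$ which is uniform in $\varepsilon$. The next estimate uses only its response to the addition of one point.

**Proposition 10.** *For every $R\ge1$,*
$$\varepsilon^2\,|\mathbb E\Lambda(W_R)|\le C\kappa^{1/2}\omega(R)\,N_\varepsilon(\bar v). \tag{4.12}$$

*Proof. Step 1: the response of $\Lambda$.* Write $\|\cdot\|_z$ for the norm of $L^2(O_z\cap G)$. For $g\in\mathcal X$, let $h$ be the element of $\mathcal R_\varepsilon g+H_\varepsilon$ which is $a$-orthogonal to $H_\varepsilon$. Then
$$\|\nabla h\|_{L^2(G)}\le C\|\nabla g\|_{L^2(G)},\qquad\Lambda(g)=-\int_Gf_\varepsilon\cdot h .$$
Keep $g$ fixed and put $w=h^+-h\in H^1_0(G)$. This field is divergence free and is rigid in the particles common to both configurations. Let $\sum'$ run over $P_\varepsilon^+\setminus P_\varepsilon$, and $\sum''$ over $P_\varepsilon\setminus P^+_\varepsilon$.

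Test the equation of $h^+$ with $\mathcal R^+_\varepsilon w$, and that of $h$ with $\mathcal R_\varepsilon w$. Since $Dw=-Dh$ in the new particles,
$$a(w,w)=-{\sum}'a(h^+,K_ch)-{\sum}''a(h,K_cw)\le C\big(\|Dh\|_z+\|Dw\|\big)\|Dh\|_z .$$
Thus $\|\nabla w\|\le C\|Dh\|_z$.

Next, $a(v,h)=0$ and $a(\mathcal R_\varepsilon^+v,h^+)=0$. Therefore $a(v,w)=\sum'a(K_cv,h^+)$. Testing (4.7) with $\mathcal R_\varepsilon w$ now gives
$$\int_G f_\varepsilon\cdot w={\sum}'a(K_cv,h^+)+{\sum}''\Big(\int_G f_\varepsilon\cdot K_cw-a(v,K_cw)\Big).$$
We conclude that
$$|\Lambda^+(g)-\Lambda(g)|\le C\big(\|Dv\|_z+\|f_\varepsilon\|_z\big)\|\nabla h\|_z. \tag{4.13}$$
The left side vanishes if $t(z)<\kappa-\rho$, since then $P^+_\varepsilon=P_\varepsilon$.

*Step 2: decay away from the wall.* Let $k(t)=(1+|t-\kappa|)^{-3/2}$. For $t(z)\ge\kappa-\rho$ we claim that
$$\|\nabla h\|_z\le C\,r_*(z)^{3/2}\,k(t(z))\,\|\nabla g\|_{L^2(G)}. \tag{4.14}$$
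Put $r=r_*(z)+\rho+2$ and $\ell=t(z)-\kappa-2$. If $\ell\le r$, the claim follows from the energy bound for $h$. Otherwise $B(z,\ell)\subset G$, and every particle meeting this ball is retained. Then (F2) applies and gives (4.14).

*Step 3: the covariance.* For $0\le\sigma\le1$, construct $\eta_\sigma$ by keeping each point of $\eta$ with probability $\sigma$ and adding an independent Poisson process of intensity $(1-\sigma)\mu$. It has the law of $\eta$. The covariance identity [21, Theorem 20.2] states that
$$\operatorname{Cov}(F,F')=\int_0^1\!\!\int\mathbb E\big[(F^+-F)(\eta)\,(F'^+-F')(\eta_\sigma)\big]\,d\mu\,d\sigma, \tag{4.15}$$
provided $F,F'\in L^2(\mathbb P)$ and both differences belong to $L^2(\mathbb P\otimes\mu)$.

We regard $\Lambda$ and $W_R$ as $\mathcal X$-valued random variables and check these conditions for fixed $\varepsilon$ and $R$. The variable $\Lambda$ is bounded, and $\Lambda^+=\Lambda$ for $z$ outside a bounded set. By Poincaré's inequality, $W_R\in L^2(\mathbb P;\mathcal X)$ and
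$$\|W_R^+-W_R\|_{\mathcal X}\le C_{\varepsilon,R}\|\nabla(W^+-W)\|_{L^2(B_L)}$$
for some $L=L(\varepsilon,R)$. By stationarity and (4.5),
$$\int\mathbb E\|\nabla(W^+-W)\|^2_{L^2(B_L)}\,d\mu\le C|B_L|.$$

We may thus apply (4.15) to the coordinates in an orthonormal basis of $\mathcal X$ and sum. Since $\mathbb EW_R=0$,
$$\mathbb E\Lambda(W_R)=\int_0^1\!\!\int\mathbb E\big[(\Lambda^+-\Lambda)(g_\sigma)\big]\,d\mu\,d\sigma,\qquad g_\sigma=(W_R^+-W_R)(\eta_\sigma).$$
Estimates (4.13)–(4.14) hold for all $g$ simultaneously, so they apply to $g_\sigma$. Use Hölder's inequality with exponents $2$, $p$ and $2p/(p-2)$, the last one for $r_*^{3/2}$. With (4.6) and the definition of $Z$ we find
$$|\mathbb E\Lambda(W_R)|\le C\omega(R)\int_{t(z)\ge\kappa-\rho}k(t(z))\big(\|E\|_z^2+\mathbb E\|Z\|_z^2+\|f_\varepsilon\|_z^2\big)^{1/2}dz .$$

The weight $k$ is integrable on $\mathbb R$. Where $\varepsilon z$ is outside a fixed tubular neighbourhood of $\partial\Omega$, it is $O(\varepsilon^{3/2})$. Together with the trace inequality, this gives
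$$\varepsilon^2\int_{t(z)\ge\kappa-\rho}k(t(z))\,dz\le C,\qquad\varepsilon^2\int_Gk(t)|E|^2\le CN_\varepsilon(\bar v)^2 .$$
Also $\varepsilon^2\|f_\varepsilon\|^2_{L^2(G)}=\varepsilon\|\mathcal L\bar v\|^2\le CN_\varepsilon(\bar v)^2$. Finally, $k\le1$, and the values of $k(t(\cdot))$ on $O_z$ are comparable. The Cauchy–Schwarz inequality in $z$ and (4.8) give (4.12). ∎

The constants in (4.8) and (4.12) depend on $\Omega$ only through its volume, its tubular neighbourhood, and its trace and Bogovskii constants. They are therefore unchanged when $\Omega$ is rotated.

### 4.5 Incremental correction, the 4th part: the boundary layer

**Proposition 11.** *For every $\nu$ and $s\perp\nu$, problem (2.6) has a unique solution, and*
$$\big\langle|\nabla\beta^{\nu,s}-s\otimes\nu-\nabla\psi_{s\otimes\nu}|^2\big\rangle_\nu\le C\kappa|s|^2. \tag{4.16}$$
*The function $m_R(\nu(\cdot))$ is bounded and measurable on $\partial\Omega$. For $\bar v\in\mathcal V\cap C^\infty(\overline\Omega)$,*
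$$\lim_{\varepsilon\to0}X_{\varepsilon,R}=\int_{\partial\Omega}m_R(\nu)\cdot\partial_\nu\bar v\,dS. \tag{4.17}$$

*Proof. Step 1: compactness.* Let $\bar v$ be smooth and put $s(x)=\partial_\nu\bar v(x)$. For a random field $F$ and $x\in\partial\Omega$, define
$$\mathcal U_\varepsilon F(x,t;\eta)=F(y;T_{-y}\eta),\qquad y=x/\varepsilon+t\nu(x).$$
If $F$ is stationary, then $\mathcal U_\varepsilon F=F(0;\eta)$. In these coordinates $\varepsilon^2dy=(1+O(\varepsilon |t|))\,dS\,dt$.

By (4.9), along a subsequence, $\mathcal U_\varepsilon v\rightharpoonup V_0$ and $\mathcal U_\varepsilon\nabla v\rightharpoonup V_1$ in $L^2(\partial\Omega\times(-\ell,\ell)\times\mathbb P)$ for every $\ell$. Set
$$v_{\varepsilon,x}(y;\eta)=v(x/\varepsilon+y;T_{-x/\varepsilon}\eta),\qquad\beta_x(y;\eta)=V_0(x,y\cdot\nu(x);T_y\eta).$$
The field $\beta_x$ is $\nu(x)$-stationary and vanishes outside $\mathbb H_{\nu(x)}$. We claim that, weakly in $L^2(\partial\Omega\times B_\ell\times\mathbb P)$,
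$$v_{\varepsilon,x}\rightharpoonup\beta_x,\qquad\nabla v_{\varepsilon,x}\rightharpoonup V_1(x,y\cdot\nu(x);T_y\eta). \tag{4.18}$$

Indeed, write $x/\varepsilon+y=x'/\varepsilon+t'\nu(x')$ with $x'\in\partial\Omega$. Then $v_{\varepsilon,x}(y;\eta)=\mathcal U_\varepsilon v(x',t';T_y\eta)$, and similarly for the gradient. In a local orthonormal frame put $y=a_1e_1(x)+a_2e_2(x)+t\nu(x)$. The map $(x,t)\mapsto(x',t')$ tends to the identity in $C^1$, uniformly for bounded $(a_1,a_2,t)$. Changing variables shows that the fields in (4.18) are bounded in $L^2$.

Now test against a continuous compactly supported function of $(x,y)$ with values in $L^2(\mathbb P)$, and move $T_y$ onto this function. The shifts act strongly continuously on $L^2(\mathbb P)$. The same change of variables therefore gives convergence for each $(a_1,a_2)$. Integration in $(a_1,a_2)$ proves (4.18). In particular, the second limit in (4.18) is $\nabla\beta_x$.

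*Step 2: the limit problem.* The field $v_{\varepsilon,x}$ solves the adjoint problem in $G-x/\varepsilon$, with a force of size $O(\varepsilon)$. Its particles have the centres $c\in P$ with $t(x/\varepsilon+c)>\kappa$. We have $t(x/\varepsilon+c)\to c\cdot\nu(x)$, and almost surely no centre lies on the plane $c\cdot\nu(x)=\kappa$. Thus, for almost every $(x,\eta)$, these particles eventually coincide with those of $I_{\nu(x)}$ on each bounded set. By dominated convergence and (4.18), $\beta_x$ is $I_{\nu(x)}$-admissible.

Take a divergence-free $\varphi\in C_c^\infty(\mathbb R^3)$, and let $x$ range over a compact set on which $\operatorname{supp}\varphi\subset\mathbb H_{\nu(x)}$. For small $\varepsilon$, the rigidification of $\varphi$ is a test field for $v_{\varepsilon,x}$. It converges to $\mathcal R_{\nu(x)}\varphi$ in $H^1$, in mean square with respect to $(x,\eta)$. Hence $a(\beta_x,\mathcal R_{\nu(x)}\varphi)=0$ almost everywhere. Using a countable dense family of fields $\varphi$, we obtain the equation in (2.6) for almost every $x$.

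For $t>0$, the field $\mathcal U_\varepsilon(\nabla v-Z)$ converges strongly to $s\otimes\nu+\nabla\psi_{s\otimes\nu}(0)$, locally in $t$. Lower semicontinuity in (4.8) gives
$$\int_{\partial\Omega}\big\langle|\nabla\beta_x-s\otimes\nu-\nabla\psi_{s\otimes\nu}|^2\big\rangle_{\nu(x)}\,dS\le C\kappa\|\bar v\|^2_{H^2}. \tag{4.19}$$
So for almost every $x$, the field $\beta_x$ solves (2.6) with data $\nu(x),s(x)$.

*Step 3: every direction occurs.* Given $\nu$ and $s\perp\nu$, rotate a fixed smooth container so that $\Omega\cap B_2=\mathbb H_\nu\cap B_2$. Fix a radial function $0\le\xi\in C_c^\infty(B_1)$, equal to $1$ on $B_{1/2}$, and take
$$\bar v=\operatorname{curl}\big(\tfrac12\xi(x)(x\cdot\nu)^2\,s\times\nu\big). \tag{4.20}$$
Then $\bar v\in\mathcal V$ and $\partial_\nu\bar v=\xi s$ on $\partial\Omega$. By (4.19), some $x\in\partial\Omega\cap B_{1/2}$ gives a solution of (2.6) satisfying (4.16). Uniqueness is Lemma 6(ii). It follows that $\beta_x=\beta^{\nu(x),s(x)}$ almost everywhere, in any container, and that the whole family converges in Step 1.

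*Step 4: the limit of $X_{\varepsilon,R}$.* Apply $\mathcal U_\varepsilon$ to its integrand. The factors $v$ and $Dv$ converge weakly. The factor $\tau$ is stationary. The factor $\chi-\chi_\varepsilon$ converges boundedly almost everywhere, as in Step 2. Since $\nabla t=\nu$ and $\nabla^2t=O(\varepsilon)$, the factor $D\Gamma_\varepsilon$ converges strongly to its flat counterpart in (2.7). This proves (4.17).

It also shows that $x\mapsto m_R(\nu(x))\cdot s(x)$ is measurable. Every smooth tangential field $s$ occurs in this way: use (4.20) with the distance to $\partial\Omega$ in place of $x\cdot\nu$, and with a cut-off equal to $1$ near $\partial\Omega$. Hence $m_R(\nu(\cdot))$ is measurable. It is bounded by (2.7) and (4.16). ∎

### 4.6 The very weak limit and proof of Theorem 1

Propositions 9–11 give, for smooth $\bar v\in\mathcal V$,
$$\limsup_{\varepsilon\to0}\Big|\int_\Omega\mathbb Eu^\varepsilon\cdot\mathcal L\bar v-\int_{\partial\Omega}m_R(\nu)\cdot\partial_\nu\bar v\,dS\Big|\le C\kappa^{1/2}\omega(R)\|\bar v\|_{H^2}. \tag{4.21}$$
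Apply this to (4.20) with two radii $R$ and $R'$. We obtain
$$|m_R(\nu)-m_{R'}(\nu)|\le C\kappa^{1/2}(\omega(R)+\omega(R'))$$
for every $\nu$. Thus the limit (2.8) exists and
$$\sup_\nu|m(\nu)-m_R(\nu)|\le C\kappa^{1/2}\omega(R). \tag{4.22}$$
In particular $U^{sl}(\nu(\cdot))\in L^\infty(\partial\Omega)$. The first integral in (4.21) does not involve $j$ or $\theta$, so neither does $m$.

Let $\mathcal F_\varepsilon(\bar v)=\int_\Omega(\mathbb Eu^\varepsilon-U)\cdot\mathcal L\bar v$. Propositions 9 and 10 with $R=1$, together with (2.10) and the trace inequality, give
$$|\mathcal F_\varepsilon(\bar v)|\le C_\kappa N_\varepsilon(\bar v)\qquad\forall\bar v\in\mathcal V.$$
By (4.21)–(4.22), $\mathcal F_\varepsilon(\bar v)\to0$ for smooth $\bar v$. By density, this holds for all $\bar v\in\mathcal V$.

Since $\mathbb Eu^\varepsilon-U\in L^2_\sigma(\Omega)$, there is a bounded family $\bar v_\varepsilon\in\mathcal V$ with $\mathcal F_\varepsilon(\bar v_\varepsilon)=\|\mathbb Eu^\varepsilon-U\|_{L^2(\Omega)}$. Every sequence $\varepsilon\to0$ has a subsequence along which $\bar v_\varepsilon$ converges in $H^1$ to some $\bar v\in\mathcal V$. Along it,
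$$\|\mathbb Eu^\varepsilon-U\|_{L^2(\Omega)}\le|\mathcal F_\varepsilon(\bar v)|+C_\kappa N_\varepsilon(\bar v_\varepsilon-\bar v)\to0 .$$
This proves (2.11).

It remains to prove (2.12). Take $\xi\in C_c^\infty(\Omega)$ with $0\le\xi\le1$, and apply Lemma 5 to $u$ and $V=\xi(\varepsilon\cdot)W$. The functional (4.11) has mean square norm at most $C_\kappa\varepsilon^{-2}$. The terms containing $\nabla\xi$ have mean square $o(\varepsilon^{-3})$ by (4.3). With Poincaré's inequality for $u-V$, this gives
$$\limsup_{\varepsilon\to0}\ \mathbb E\Big(\varepsilon^3\|\nabla(u-W)\|^2_{L^2(G)}+\varepsilon^5\|u\|^2_{L^2(G)}\Big)\le C\,|\Omega\cap\{\xi\ne1\}| .$$
Since $\xi$ is arbitrary, the left side is zero.

For a vector field $F\in C_c^\infty(\Omega)$ and small $\varepsilon$, the identity $\chi-\lambda=\operatorname{div}b$ now yields
$$
\begin{aligned}
\mathbb E\int_\Omega(\chi_\varepsilon(\cdot/\varepsilon)-\lambda)\,u^\varepsilon\cdot F&=-\varepsilon^3\,\mathbb E\int_GF(\varepsilon\cdot)\cdot(\nabla u)b-\varepsilon^4\,\mathbb E\int_Gu\cdot(\nabla F)(\varepsilon\cdot)\,b\\
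&\longrightarrow-\mathbb E[(\nabla W)b]\cdot\int_\Omega F .
\end{aligned}
$$
Integration by parts for stationary fields and the mean ergodic theorem give
$$\mathbb E[\chi(W-W_R)]=-\mathbb E[(\nabla W-\nabla W_R)b]\to-\mathbb E[(\nabla W)b]\qquad(R\to\infty).$$
Together with (2.11), this proves (2.12). ∎

## 5 Proof of Theorem 2

Fix $\nu$ and a unit vector $s\perp\nu$. Write
$$t=y\cdot\nu,\qquad\beta=\beta^{\nu,s},\qquad J=J_{s\otimes\nu},\qquad w=\beta-ts-\psi_{s\otimes\nu}.$$
By $\nu$-stationarity, $\bar\beta=\mathbb E\beta$ depends only on $t$.

*Step 1: the mean profile in the particle-free layer.* We show that
$$\bar\beta(t)=t\,M(\nu)s\qquad\text{for }0<t<\kappa-1. \tag{5.1}$$
Incompressibility and $\bar\beta(0)=0$ give $\bar\beta\cdot\nu=0$.

Put $\Sigma=2Dw-(\chi-\chi_\nu)J$. By (4.16), $\langle|\Sigma|^2\rangle_\nu<\infty$. By (F1), outside $I_\nu$ the field $\Sigma$ equals $2D\beta-J$ up to a multiple of $\mathrm{Id}$. Since $\operatorname{div}J=0$, equation (2.6) gives
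$$\int\Sigma:D\varphi=0 \tag{5.2}$$
for every $I_\nu$-test field $\varphi$ vanishing outside $\mathbb H_\nu$.

Take $s'\perp\nu$, $\alpha\in C_c^\infty(0,\kappa-1)$, $\ell>\kappa+1$ and $L>2\ell$. Let $\xi_\ell(t)$ be a cut-off equal to $1$ for $t<\ell$ and to $0$ for $t>2\ell$, with $|\xi_\ell'|\le2/\ell$. Let $\xi_0$ be a smooth function of integral one, supported in the unit disc of $\nu^\perp$. With $y'=y-t\nu$, consider the field
$$\xi_0(y'/L)\,\xi_\ell(t)\Big(\int_0^t\alpha\Big)s' .$$
Its tangential derivatives, and hence its divergence, have $L^2$ norm at most $C_\ell$. Remove the divergence in $B_{2L}\cap\mathbb H_\nu$ and apply $\mathcal R_\nu$. Since $\alpha(t)$ vanishes on $I_\nu$, the resulting test field satisfies
$$\big\|D\varphi-\xi_0(y'/L)\,\alpha(t)\,(s'\otimes\nu)^{sym}\big\|\le CL\ell^{-1/2}+C_\ell ,$$
with constants depending also on $\alpha$ and $s'$.

Insert it in (5.2), take expectations and divide by $L^2$. We have $\mathbb E\|\Sigma\|^2_{L^2(B_{3L}\cap\mathbb H_\nu)}\le C_\kappa L^2$. Letting $L\to\infty$ and then $\ell\to\infty$ therefore gives
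$$\int_0^{\kappa-1}\alpha(t)\,s'\cdot\mathbb E[2D\beta-J]\,\nu\,dt=0 .$$
Now $s'\cdot\mathbb E[2D\beta]\nu=s'\cdot\bar\beta'(t)$ and $s'\cdot(\mathbb EJ)\nu=s'\cdot M(\nu)s$. This proves (5.1).

*Step 2: the remaining terms.* From (4.16) and $\beta=0$ on the wall,
$$\langle1_{t<\kappa+1}|\nabla\beta|^2\rangle_\nu\le C\kappa,\qquad\mathbb E|\beta(t\nu)|^2\le C\kappa^2\quad(0<t<\kappa+1). \tag{5.3}$$
By (4.22), $|m-m_1|\le C\kappa^{1/2}$. In formula (2.7) for $m_1$, the term with $\tau$ is $O(\kappa)$ and the term with $A_1$ is $O(\kappa^{1/2})$.

Let $\xi(t)$ be equal to $1$ for $t\le\kappa-1$, to $0$ for $t\ge\kappa$, and affine in between. In $\mathbb H_\nu$, the functions $\chi-\chi_\nu$ and $\xi\chi$ differ only where $|t-\kappa|\le1$. Hence, by (5.3),
$$m(\nu)\cdot s=-\langle\xi\chi\,e\cdot\beta\rangle_\nu+O(\kappa).$$
Write $\chi=\lambda+\operatorname{div}b$. Tangential derivatives of $\nu$-stationary fields have zero mean, and $\beta$ vanishes on the wall. Integration by parts and (5.3) give
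$$|\langle\xi(\operatorname{div}b)\,e\cdot\beta\rangle_\nu|=|\langle b\cdot\nabla(\xi\,e\cdot\beta)\rangle_\nu|\le C\kappa .$$
With (5.1) we arrive at
$$m(\nu)\cdot s=-\lambda\int_0^{\kappa-1}t\,e\cdot M(\nu)s\,dt+O(\kappa)=-\frac{\lambda\kappa^2}{2}\,M(\nu)e_{\tan}\cdot s+O(\kappa).$$
Since $M(\nu)^{-1}$ is uniformly bounded, this proves (2.13).

*Step 3: the convection does not vanish.* For large $\kappa$, (2.13) gives $m(\nu)\ne0$ whenever $|e_{\tan}|>1/2$. The normal of a bounded smooth domain takes every direction, so this holds on a nonempty open part of $\partial\Omega$. In (2.10), $\partial_\nu\bar v$ can be any smooth tangential field. Therefore $U\not\equiv0$. ∎

## References

1. G. Allaire, C. Conca, Boundary layers in the homogenization of a spectral problem in fluid–solid structures, *SIAM J. Math. Anal.* 29 (1998).
2. S. Armstrong, T. Kuusi, J.-C. Mourrat, C. Prange, Quantitative analysis of boundary layers in periodic homogenization, *Arch. Ration. Mech. Anal.* 226 (2017).
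3. A. Basson, D. Gérard-Varet, Wall laws for fluid flows at a boundary with random roughness, *Comm. Pure Appl. Math.* 61 (2008).
4. G. K. Batchelor, Sedimentation in a dilute dispersion of spheres, *J. Fluid Mech.* 52 (1972).
5. C. W. J. Beenakker, P. Mazur, Is sedimentation container-shape dependent?, *Phys. Fluids* 28 (1985).
6. A. Bourgeat, A. Mikelić, S. Wright, Stochastic two-scale convergence in the mean and applications, *J. Reine Angew. Math.* 456 (1994).
7. D. Bruneau, F. Feuillebois, R. Anthore, E. J. Hinch, Intrinsic convection in a settling suspension, *Phys. Fluids* 8 (1996).
8. R. E. Caflisch, J. H. C. Luke, Variance in the sedimentation speed of a suspension, *Phys. Fluids* 28 (1985).
9. T. Carraro, C. Goll, A. Marciniak-Czochra, A. Mikelić, Effective interface conditions for the forced infiltration of a viscous fluid into a porous medium using homogenization, arXiv:1401.6278.
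10. M. Duerinckx, A. Gloria, Quantitative homogenization theory for random suspensions in steady Stokes flow, *J. Éc. polytech. Math.* 9 (2022); numbering as in arXiv:2103.06414.
11. M. Duerinckx, A. Gloria, Sedimentation of random suspensions and the effect of hyperuniformity, *Ann. PDE* 8 (2022).
12. M. Duerinckx, A. Gloria, Batchelor's formula and infrared renormalization for sedimentation, arXiv:2607.09995.
13. G. P. Galdi, *An Introduction to the Mathematical Theory of the Navier–Stokes Equations*, 2nd ed., Springer, 2011.
14. U. Geigenmüller, P. Mazur, Sedimentation of homogeneous suspensions in finite vessels, *J. Stat. Phys.* 53 (1988).
15. D. Gérard-Varet, N. Masmoudi, Homogenization and boundary layers, *Acta Math.* 209 (2012).
16. D. Gérard-Varet, A. Mecherbet, Analysis of a sedimenting suspension near a vertical wall, arXiv:2404.05539.
17. M. Giaquinta, G. Modica, Non linear systems of the type of the stationary Navier–Stokes system, *J. Reine Angew. Math.* 330 (1982).
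18. M. Hillairet, R. M. Höfer, Hindered settling of well-separated particle suspensions, arXiv:2301.09547.
19. W. Jäger, A. Mikelić, On the boundary conditions at the contact interface between a porous medium and a free fluid, *Ann. Scuola Norm. Sup. Pisa* 23 (1996).
20. V. V. Jikov, S. M. Kozlov, O. A. Oleinik, *Homogenization of Differential Operators and Integral Functionals*, Springer, 1994.
21. G. Last, M. Penrose, *Lectures on the Poisson Process*, Cambridge University Press, 2017.
22. S. Neukamm, M. Varga, Stochastic unfolding and homogenization of spring network models, *Multiscale Model. Simul.* 16 (2018).
23. P. Nozières, A local coupling between sedimentation and convection: application to the Beenakker–Mazur effect, *Physica A* 147 (1987).
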